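\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bd}{\partial}
\newcommand{\db}{\bar\partial}

\begin{document}

\title{\bf The symplectic classification of Donaldson submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the Donaldson submanifolds of sufficiently divisible degree up to symplectomorphism, in every dimension. The complete invariant is homotopical. In particular, two symplectic forms that have the same rational cohomology class and are homotopic as non-degenerate forms have symplectomorphic Donaldson submanifolds. A symplectic manifold with the invariant of a projective manifold has projective Donaldson submanifolds. As an application we obtain symplectomorphic complete intersections with different multidegrees in every complex dimension at least two.
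\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq4$ with $[\omega]$ rational. Donaldson \cite{Do1} constructed symplectic submanifolds $Z_k(M)\subset M$ dual to large multiples $k[\omega]$. They are the zero sets of asymptotically holomorphic, uniformly transverse sections of line bundles, and their inclusions are $(n-1)$--connected. We call them {\em Donaldson submanifolds}. Auroux \cite{Au1} proved that for large $k$ they are independent of the sections up to isotopy, and Giroux \cite{Gi} proved that their complements are Weinstein. When $M$ is projective they are the smooth hypersurface sections.

Fern\'andez and Mu\~noz \cite{FM} tested these submanifolds against two properties of K\"ahler manifolds. They showed that $Z_k(M)$ is formal whenever $M$ is $(n-2)$--formal, and that it satisfies the hard Lefschetz theorem exactly when $M$ does so in degrees at most $n-2$. Thus $Z_k(M)$ can resemble a K\"ahler manifold when $M$ does not, because part of $M$ is forgotten.

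In this paper we determine exactly what is remembered. We say that two such manifolds $(M_0,\omega_0)$ and $(M_1,\omega_1)$ have the same {\em hyperplane type} if there are a connected CW--complex $B$ with finite skeleta, a class $a\in H^2(B;\QQ)$, a stable complex vector bundle $\xi$ over $B$, and maps $f_i\colon M_i\to B$ such that:
\begin{enumerate}
\item each $f_i$ is $(n-1)$--connected;
\item $f_i^*a=[\omega_i]$, and $f_i^*\xi$ is stably isomorphic to the complex bundle $TM_i$;
\item $a\cap f_{0*}[M_0]=a\cap f_{1*}[M_1]$ in $H_{2n-2}(B;\QQ)$.
\end{enumerate}
A statement holds for {\em sufficiently divisible} $k$ if it holds for all positive multiples of some positive integer. Our main result, Theorem~\ref{main}, is the following.

\medskip
\noindent{\em $M_0$ and $M_1$ have the same hyperplane type if and only if, for sufficiently divisible $k$, there is a symplectomorphism $Z_k(M_0)\cong Z_k(M_1)$ under which the normal bundles are isomorphic.}
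\medskip

This is a uniqueness $h$--principle for a class of closed symplectic manifolds, and the class includes $4$--manifolds. The Donaldson submanifolds of a simply connected symplectic $6$--manifold are determined by four characteristic numbers and a subgroup of $\ZZ^2$ (Proposition~\ref{six}). They do not see its Gromov--Witten invariants. If $M$ has the hyperplane type of a projective manifold, then $Z_k(M)$ is symplectomorphic to a projective manifold (Corollary~\ref{cor}). The proof gives no bound on $k$.

The closest earlier results concern diffeomorphism types. They are Freedman's uniqueness theorems for taut submanifolds \cite{Fr}, and the theorem of Kreck and Traving on complete intersections of highly divisible degree \cite{Kr}. Our invariant is modelled on Kreck's normal types. Those surgery arguments do not give symplectomorphisms, nor diffeomorphisms in dimension four. On the symplectic side, Auroux \cite{Au3} classified four-dimensional Lefschetz fibrations up to fibre sums with a fixed fibration, and Catanese \cite{Ca} found symplectomorphic surfaces of general type that are not deformation equivalent.

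The proof uses symplectic manifolds with concave boundary, which we call caps. A cap contains closed Donaldson submanifolds, and these do not change when a Weinstein cobordism is attached to its boundary. Hence $M_i$ may be replaced by a neighbourhood of one Donaldson submanifold $X_i$. By induction on the dimension, $X_0$ and $X_1$ have a common Donaldson submanifold. Using overtwisted contact structures, we enlarge the neighbourhood of $X_0$ until it contains branched covers of both $X_0$ and $X_1$. We then shrink it to a neighbourhood of their union, in which $X_0$ and $X_1$ play the same role.

Section~\ref{caps} introduces caps, and Section~\ref{analysis} constructs their Donaldson submanifolds. Section~\ref{bordism} contains the bordism theory and the contact topology. The exchange of $X_0$ and $X_1$ is carried out in Section~\ref{exchange}, and the induction in Section~\ref{classification}. Section~\ref{examples} gives examples.

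\section{Caps and Weinstein cobordisms}\label{caps}

A {\em polarization} of a symplectic manifold $(W,\omega)$ is a Hermitian line bundle $L$ with a unitary connection $\nabla$ of curvature $-2\pi i\omega$. A nowhere zero local section $v$ of $L^k$ defines a primitive $\lambda_v$ of $\omega$ by
$$\nabla(v/|v|)=-2\pi ik\,\lambda_v\otimes v/|v|.$$
For an almost complex structure $J$ we write $\nabla=\bd+\db$ and $d^c\phi=-\frac1{2\pi}d\phi\circ J$. We call $v$ {\em holomorphic} if $\db v=0$; no integrability is assumed. Directly from the definitions,
\begin{equation}\label{potential}
\db v=0\iff\lambda_v=d^c\bigl(-\tfrac1k\log|v|\bigr).
\end{equation}

A {\em Liouville cobordism} is a compact manifold $C$ with a symplectic form $d\lambda$ whose Liouville field points inwards along $\bd_-C$ and outwards along $\bd_+C$. We allow $\bd_-C=\emptyset$. It is {\em Weinstein} if the Liouville field is gradient-like for a Morse function having $\bd_\pm C$ as its extreme levels \cite{CE}. It is {\em of Weinstein type} if it can be deformed to a Weinstein cobordism through Liouville cobordisms. By Gray's theorem, after rescaling and inserting collars, such a deformation can be taken constant near $\bd_+C$.

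\begin{lemma}\label{convex}
{\rm(i)} A Liouville cobordism with $\lambda=d^c\phi$, where $d\lambda$ tames $J$ and $\phi$ is locally constant on $\bd C$, is of Weinstein type.

{\rm(ii)} A Weinstein cobordism can be deformed near its critical points so that $\lambda=d^c\phi$, for a compatible $J$ and a function $\phi$ with extreme levels $\bd_\pm C$. Such a pair $(J,\phi)$ can be prescribed near $\bd C$ and near a compact union of trajectories running from $\bd_-C$ to $\bd_+C$.
\end{lemma}

\begin{proof}
Let $Y$ be the Liouville field. In (i) we have $d\phi(Y)=2\pi\,d\lambda(Y,JY)$, and $|d\phi|$ is comparable to $|Y|$. So $Y$ is gradient-like. The hypotheses survive a small perturbation making $\phi$ Morse. The boundary values of the function can then be made extreme in a collar.

For (ii), deform the structure to the standard quadratic model near each critical point \cite[Chapter 12]{CE}. There the assertion holds with the flat $J$. The function can be given the prescribed values by a reparametrization of slope one near the critical values, followed by interpolation in collars and across the given trajectories. Away from the critical points let $\iota_{Y'}d\lambda=-d\phi$. Then $\lambda=d^c\phi$ holds if $JY=Y'/2\pi$ and $J$ preserves $\ker\lambda\cap\ker d\phi$. The compatible structures with these properties are the sections of a bundle with contractible fibres.
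\end{proof}

\begin{definition}
A {\em cap} is a compact polarized symplectic manifold $W$, with a unit section $u$ of $L$ near $\bd W$ such that the Liouville field of $\lambda_u$ points inwards. The boundary may be empty. The $k$--th power $W^{(k)}$ is $(W,k\omega,L^k,u^k)$.

A {\em deformation} is a smooth family of caps. A cap $W$ is an {\em extension} of a cap $W'\subset W$ if $W=W'\cup C$, the polarizations agree on $W'$, and the two unit sections extend to one section $u$ over $C$ for which $(C,\lambda_u)$ is a cobordism of Weinstein type from $\bd W$ to $\bd W'$.

A {\em chain} is a finite sequence of deformations, extensions and inverses of extensions.
\end{definition}

We regard a chain as a family $W_t$, $0\leq t\leq1$, with finitely many jumps. Its {\em trace} is the manifold $\cW=\bigcup W_t\times\{t\}$, with corners rounded. Its boundary consists of $W_0$, $W_1$ and a side $\bd'\cW$, which is formed by the boundaries $\bd W_t$ and the cobordisms. The bundle $L$ is defined on $\cW$ and the section $u$ on $\bd'\cW$. Inserting deformations supported in the cobordisms does not change the trace. So we may always suppose that the cobordisms in a chain are as in Lemma~\ref{convex}(ii).

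The basic example is the following. Let $X$ be closed and polarized, with a compatible almost complex structure. The connection defines an almost complex structure $J$ on the total space of $\pi\colon L\to X$. The tautological section $z$ of $\pi^*L$ is holomorphic, and so are the pull-backs of holomorphic sections. Give $\pi^*L$ the norm
$$\|\cdot\|=(1+|z|^2)^{-1/2}|\cdot|,$$
and the unitary connection with the same operator $\db$. Let $\alpha$ be the connection contact form on the unit circle bundle $P$, with $d\alpha=\pi^*\omega$. By (\ref{potential}),
\begin{equation}\label{model}
\lambda_z=\rho\,\alpha,\qquad\rho=(1+|z|^2)^{-1}.
\end{equation}
The form $\rho\,\pi^*\omega+d\rho\wedge\alpha$ is symplectic and compatible with $J$, also along the zero section. The sets $\{\rho\geq\rho_0\}$ are caps with $u=z/\|z\|$. They differ by collars, and we write $W(X)$ for any of them or for their union.

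\begin{lemma}\label{normal}
Let $M$ be closed and polarized, and let $Z$ be a Donaldson submanifold, cut out by a section $s$ of $L^k$ and polarized by $L^k$. Then $M^{(k)}$ is an extension of $W(Z)$, with unit section homotopic to $s/|s|$.

Choose any connection on $L|_Z$ with curvature $-2\pi i\omega$, and any compatible almost complex structure on $Z$. After deforming $\nabla$ and $s$, there is a compatible $J$ on $M$ such that $s$ is holomorphic and $(M^{(k)},J,s)$ agrees near $Z$ with $(W(Z),J,z)$.
\end{lemma}

\begin{proof}
The symplectic neighbourhood theorem identifies a neighbourhood of $Z$ with one in $W(Z)$. The identification lifts to the line bundles with connection, since these agree on $Z$ and have the same curvature. Near $Z$ the section $s$ is homotopic to $z$ through sections vanishing transversally on $Z$. For each such section the Liouville field is transverse to the small level sets of its norm. So the complement of a small disc bundle deforms to the complement of a small tube $\{|s|<\epsilon\}$, which is of Weinstein type by \cite{Gi}.

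A change of connection on $L|_Z$ deforms $W(Z)$, and by Gray's theorem the complement can be carried along. The last assertion now follows from Lemma~\ref{convex}(ii) and (\ref{potential}).
\end{proof}

\section{Donaldson submanifolds of caps}\label{analysis}

The aim of this section is the following theorem.

\begin{theorem}\label{invariance}
Let $W_t$ be a chain whose ends are closed. For every large $k$ there is a section $s$ of $L^k$ over the trace, with ${\rm Re}(s/u^k)>0$ on $\bd'\cW$, such that $s|_{W_t}$ vanishes transversally along a symplectic submanifold $Z_t$, and $Z_0$, $Z_1$ are Donaldson submanifolds. In particular, $Z_0$ and $Z_1$ are symplectomorphic.
\end{theorem}

Near the boundary we add to a Donaldson section an exponentially large holomorphic section, which pushes the zero set inwards. Related constructions are the hypersurfaces avoiding an isotropic submanifold \cite{AGM}, and the Lefschetz fibrations on Stein domains \cite{GP}.

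Let $W$ be a cap of dimension $2m$, slightly enlarged across its boundary. A {\em barrier} consists of a compatible $J$, a cobordism $C\subset W$ with $\bd_-C=\bd W$ over which $u$ extends, and a function $\phi$ on $C$ with extreme levels $\bd_\pm C$ and $\lambda_u=d^c\phi$. It is a {\em collar barrier} if $\phi$ has no critical points. A closed manifold has the empty collar barrier. By the proof of Lemma~\ref{convex}, collar barriers exist in families, and any two are joined by a family after shrinking the collars.

In this section norms and distances refer to the metric $k\omega(\cdot,J\cdot)$, and constants are independent of $k$. A sequence of sections $\sigma$ of $L^k$ is {\em asymptotically holomorphic} if $|\nabla^j\sigma|=O(1)$ and $|\nabla^j\db\sigma|=O(k^{-1/2})$ for $j\leq4$.

The section $v=e^{-k\phi}u^k$ is holomorphic on $C$. So $\theta=\nabla v/v$ is a $(1,0)$--form, and $d\theta$ is the curvature of $L^k$. As $\theta$ is $k$ times a fixed form, its derivatives of positive order are bounded, although $\theta$ is not. Let $\ell\subset\CC\oplus\Lambda^{1,0}$ be the line spanned by $(1,\theta)$, and let $\Pi$ be the orthogonal projection onto $\ell^\perp$. Then $\Pi$ has bounded derivatives. Write
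$$(\sigma,\bd\sigma)=\gamma\,(1,\theta)+E,\qquad E=\Pi(\sigma,\bd\sigma).$$
The zeros of $E$ are those of $\bd(\sigma/v)$, and
\begin{equation}\label{Ebound}
|E|\leq|\bd\sigma-\sigma\theta|.
\end{equation}
Let $H$ and $S$ be the symmetric $(2,0)$--parts of $\nabla\bd\sigma$ and $\nabla\theta$. Define a complex linear map $A\colon TW\to\ell^\perp\otimes L^k$ by
$$A(w)=\Pi\bigl(\bd\sigma(w),\,(H-\gamma S)(w,\cdot)\bigr).$$
For asymptotically holomorphic $\sigma$ we have
\begin{equation}\label{linear}
\Pi\nabla E=A+O(|E|+k^{-1/2}).
\end{equation}
Indeed, $\Pi\nabla E=\Pi(\nabla\sigma,\nabla\bd\sigma-\gamma\nabla\theta)$. A tensor in $T^*W\otimes\Lambda^{1,0}$ is determined by its symmetric $(2,0)$--part and its skew part. Since $\gamma\theta$ is bounded, the skew part of $\nabla\bd\sigma-\gamma\nabla\theta$ is $(\sigma-\gamma)d\theta+O(k^{-1/2})$. Finally, $|\sigma-\gamma|\leq|E|$.

We call an asymptotically holomorphic sequence {\em transverse} if there is $\eta>0$ such that, for large $k$,
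$$T_0=|\sigma|+|\bd\sigma|\geq\eta\ \hbox{ on }W,\qquad T_1=|E|+|\det A|\geq\eta\ \hbox{ on }C.$$
The first inequality is Donaldson's. The next lemma is of the kind proved in \cite{Do1,Au1,Au2}. We give a direct proof, because $W$ has boundary and $\ell$ depends on $k$.

\begin{lemma}\label{transverse}
Fix $\omega$ and $\nabla$. Consider a family of barriers, $0\leq t\leq1$, which is constant or consists of collar barriers. Then transverse sequences exist, and any two given at $t=0,1$ are joined by a family of transverse sequences with uniform constants.
\end{lemma}

\begin{proof}
Start with an asymptotically holomorphic family $\sigma_t$: scale the first sequence to zero, vary the barrier, and scale up to the second. It suffices to make this family transverse by an arbitrarily small perturbation. The perturbed ends are then joined linearly to the given ones.

The functions $T_0,T_1$ are uniformly Lipschitz in $(x,t)$, and in the $2$--jet of $\sigma$ on bounded sets. For the variable $t$ we use that $|\bd_t\theta|=O(|\theta|)$ in a family of collar barriers, while the derivative of $\Pi$ with respect to $\theta$ is $O((1+|\theta|)^{-1})$.

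Take a maximal $1$--separated set $\Lambda\subset W$. For $p\in\Lambda$ and a complex polynomial $R$ of degree at most two, let $\beta_{p,t}(R)$ be the product of $R$ with Donaldson's peak section at $p$, in Darboux coordinates adapted to $J_t$ at $p$ \cite{Do1,Au1}. These sections and their derivatives in $(x,t)$ have Gaussian decay away from $p$. The same holds for $\db\beta_{p,t}(R)$ with an extra factor $k^{-1/2}$. At points within bounded distance of $p$, the map sending $R$ to the jet $(\sigma,\bd\sigma,H)$ of $\beta_{p,t}(R)$ is an isomorphism with bounded inverse. Fix a small $\delta>0$ and put
$$\sigma'_t=\sigma_t+\sum_{p\in\Lambda}\beta_{p,t}(R_p),$$
where the $R_p$ are independent and uniformly distributed in the ball of radius $\delta$. This family is asymptotically holomorphic and $O(\delta)$--close to $\sigma_t$.

We claim that at any fixed $(x,t)$,
\begin{equation}\label{small}
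{\rm Prob}(T_i\leq\eta)=O_\delta(\eta^{2m+3/2}),\qquad i=0,1.
\end{equation}
Fix all the $R_p$ except the one nearest to $x$. The jet then has bounded density on a bounded set. This proves the claim for $T_0$, with exponent $2m+2$.

For $T_1$, trivialize $L^k$ at $x$ and take a unitary basis $\epsilon_j$ of $\Lambda^{1,0}$ with $\theta=|\theta|\epsilon_1$. Let $(e_0,e_1\epsilon_1)$ be the unit vector of $\ell$ with $e_0>0$. Then $\ell^\perp$ has the unitary basis $(-e_1,e_0\epsilon_1),(0,\epsilon_2),\dots,(0,\epsilon_m)$. Consider the $m$ bounded variations
$$\bigl(-e_0,\,-e_1\epsilon_1,\,e_0(\epsilon_1^2-S)\bigr),\qquad(0,0,\epsilon_j^2)\quad(2\leq j\leq m)$$
of $(\sigma,\bd\sigma,H)$. They do not change $E$. The $j$--th one adds $1$ to the entry $A_{jj}$ and fixes the other entries. So along these directions $\det A$ is affine in each variable, with leading monomial $A_{11}\cdots A_{mm}$. The integral of $|p+qw|^{-3/2}$ over $w$ in a fixed disc is $O(|q|^{-3/2})$. Applying this $m$ times shows that $|\det A|^{-3/2}$ has bounded integral along these directions. The condition $|E|\leq\eta$ contributes the factor $\eta^{2m}$, and (\ref{small}) follows.

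For $q\in\Lambda$ and a large number $D$, truncate the sum defining $\sigma'_t$ to the points within distance $D$ of $q$. Let $\mathcal B_q$ be the event that the truncated section has $T_0\leq2\eta$ or $T_1\leq2\eta$ at some $(x,t)$ with $d(x,q)\leq1$. Cover this set of points by $O(\eta^{-2m-1})$ balls of radius $\eta$. Then (\ref{small}) gives ${\rm Prob}(\mathcal B_q)=O_\delta(\eta^{1/2})$. Each $\mathcal B_q$ is independent of the collection of all but $O(D^{2m})$ of the others.

The Lov\'asz local lemma \cite[Chapter 5]{AS} says that finitely many events can be avoided simultaneously if each has probability at most $1/(e(d+1))$ and is independent of all but $d$ others. It applies with $\eta=D^{-5m}$ and $D$ large. The truncation error decays like a Gaussian in $D$, so it is negligible compared with $\eta$. Hence $T_0,T_1\geq\eta$ for some choice of the $R_p$.
\end{proof}

The following correction imitates \cite{Do2,Gi}.

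\begin{lemma}\label{correct}
Let $\sigma$ be transverse, and let $C'$ be a compact subset of the interior of $C$. There is a transverse sequence $\hat\sigma=\sigma+O(k^{-1/2})$ such that
$$|\db\hat\sigma|<|\bd\hat\sigma-\hat\sigma\theta|$$
on $C'$ outside a finite set. In a family, $\hat\sigma$ varies smoothly and the finite sets lie on finitely many smooth arcs.
\end{lemma}

\begin{proof}
By (\ref{linear}), $\Pi\nabla E$ has bounded inverse wherever $|E|$ is smaller than a suitable constant. Also $E$ is bounded in $C^2$. By the inverse function theorem, the zero set $\Delta$ of $E$ is uniformly separated near $C'$, it moves smoothly in families, and $|E(x)|\geq\eta'\min(1,d(x,\Delta))$ there for some $\eta'>0$.

Near each $p\in\Delta$ use normal coordinates and the radial trivialization of $L^k$. Subtract from $\sigma$ the antilinear function $\db\sigma(p)$, multiplied by a bump function of small fixed radius. We weight this correction by a fixed cut-off function of $p$, equal to $1$ near $C'$. The correction is $O(k^{-1/2})$ with its derivatives, and it changes neither $\sigma(p)$ nor $\bd\sigma(p)$. So the zero set of $E$ and the lower bound persist near $C'$. Now $\db\hat\sigma$ vanishes on that zero set, whence $|\db\hat\sigma(x)|=O(k^{-1/2})\min(1,d(x,\Delta))$. Conclude by (\ref{Ebound}).
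\end{proof}

\begin{proof}[Proof of Theorem~\ref{invariance}]
Take a barrier and a transverse sequence. Choose a level $c$ below $\phi(\bd_+C)$ and, if $\bd W\neq\emptyset$, above $\phi(\bd W)$. Let $\chi$ be a cut-off function supported in $C\setminus\bd_+C$ and equal to $1$ on $\{\phi\leq c+\delta\}$, for a small $\delta>0$. For $\zeta\in\CC$ near the unit circle, put
$$s=\chi\,e^{kc}v-\zeta\hat\sigma.$$
Where $\phi\leq c-\delta$ the first term is exponentially large, so ${\rm Re}(s/u^k)>0$. Outside $\{\phi\leq c+\delta\}$ it is exponentially small in $C^1$, so $T_0\geq\eta$ gives $|\db s|<|\bd s|$ at the zeros of $s$. At the remaining zeros,
$$\bd s=-\zeta(\bd\hat\sigma-\hat\sigma\theta),\qquad\db s=-\zeta\db\hat\sigma.$$
By Lemma~\ref{correct} the same inequality holds there, unless $e^{kc}/\zeta$ takes one of finitely many values. The inequality implies that $s$ vanishes transversally along a symplectic submanifold.

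In a one-parameter family the excluded values form finitely many arcs in $[0,1]\times\CC$, and a generic path $\zeta(t)$ avoids them. So by Lemma~\ref{transverse} we can change the level $c$, the sequence $\sigma$ and the collar barrier through sections of the required kind.

Consider next a deformation of caps. Write $\bd_t\nabla=-2\pi i\mu_t$. The vector field with $\iota_Y\omega_t=-\mu_t$, lifted horizontally to $L$, identifies the connections. On a short interval of time its flow is defined on the compact region that we need. So on such an interval $\omega$ and $\nabla$ may be supposed constant, and the preceding argument applies.

For an extension $W=W'\cup C$, use the barrier formed by $C$ and a collar of $\bd W'$. A sequence that is transverse for it is transverse for the collar barriers of $W$ and of $W'$. When $c$ lies in the collar of $\bd W'$, we get a section attached to $W'$, and ${\rm Re}(s/u^k)>0$ on all of $C$. Lowering $c$ leads to a section attached to $W$. If $W$ is closed we let $c\to-\infty$. We then arrive at $-\zeta\hat\sigma$, whose zero set is a Donaldson submanifold.

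These paths fit together along the chain. The symplectic class of $Z_t$ is $c_1(L)$, so Moser's theorem gives the last assertion.
\end{proof}

\section{Bordism and overtwisted ends}\label{bordism}

Let $B$ be a connected CW--complex with finite skeleta, carrying a stable complex bundle $\xi$ and a Hermitian line bundle $\cL$. A {\em $B$--manifold} is a compact manifold $N$ with a map $f\colon N\to B$ and a stable isomorphism $TN\cong f^*\xi$. It is thus stably complex. For a symplectic or contact manifold we require this to be its own stable complex structure. We omit $f^*$ from the notation for $\cL$.

A cap is {\em over $B$} if it is a $B$--manifold and $L$ is a power of $\cL$. For a chain over $B$ the moves must respect these data, so the trace is a $B$--manifold. The zero set of a transverse section of $\cL^k$ is a manifold over $(B,\xi-\cL^k)$.

Let $B_k$ be the unit circle bundle of $\cL^k$. The bordism group $\Omega_j(B,B_k)$ is formed by the $j$--dimensional $B$--manifolds with a unit section of $\cL^k$ over the boundary. Taking powers of the section gives a direct system. Let $\Omega_j^\infty$ be its limit.

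\begin{lemma}\label{rational}
Extend the boundary section to a transverse section, and take $1/k$ times the homology class of the zero set. This defines an isomorphism $\Omega_j^\infty\cong H_{j-2}(B;\QQ)$.
\end{lemma}

\begin{proof}
The group $\Omega_j(B,B_k)$ is the $j$--th homotopy group of the Thom spectrum of $\cL^k-\xi$, with $\xi$ of virtual rank zero. This spectrum has homology $H_{*-2}(B;\ZZ)$, on which the passage from $k$ to $kd$ is multiplication by $d$. So the limit spectrum is bounded below and has integral homology $H_{*-2}(B;\QQ)$. It is therefore rational, and its Hurewicz map is an isomorphism.
\end{proof}

We use three results on cobordisms of dimension $2m\geq4$.
\begin{enumerate}
\item[(a)] Suppose that an almost complex cobordism is built on a contact manifold from handles of index at most $m$. Then the handles can be attached as Weinstein handles, in the given homotopy class. For $m=2$ the contact manifold must be overtwisted \cite[Chapter 13]{CE}.
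\item[(b)] Every almost contact structure is homotopic to an overtwisted contact structure. On a connected manifold, a homotopy of almost contact structures between two overtwisted contact structures can be deformed to an isotopy. Both statements hold relative to the boundary \cite{El,BEM}.
\item[(c)] There is a Weinstein cobordism with trivial complex tangent bundle from an overtwisted sphere to the standard sphere. For $m\geq3$ it can be taken smoothly trivial \cite{CMP}. For $m=2$, start with the open book whose page is an annulus and whose monodromy is a negative Dehn twist. Attach two handles along the core circle, which has rotation number zero.
\end{enumerate}
The next proposition combines these as in \cite{EM}, together with the use of surgery in \cite{BCS}.

\begin{proposition}\label{cobordism}
Let $Q_\pm$ be compact contact $B$--manifolds of dimension $2m-1\geq3$ which agree near their boundaries, and suppose that $Q_+\to B$ is $(m-1)$--connected. Let $C_0$ be a $B$--bordism from $Q_-$ to $Q_+$ which is a product near $\bd Q_\pm$.

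Then $C_0$ is $B$--bordant, relative to its boundary, to a manifold that becomes a Weinstein cobordism from $Q_-\sqcup S^{2m-1}$ to $Q_+$ when an open ball is removed. The Weinstein structure is the symplectization near the side $\bd Q_\pm\times[0,1]$, and it induces the given stable complex structure.
\end{proposition}

\begin{proof}
Form the connected sum of $Q_+\times[0,1]$ with the cobordism (c) along Liouville trajectories. This is a Weinstein $B$--cobordism $C_1$ from an overtwisted manifold $Q'$ to $Q_+$. The map $Q'\to B$ is still $(m-1)$--connected. As $C_0$ is bordant to $(C_0\cup-C_1)\cup C_1$, we may replace $Q_+$ by $Q'$. So suppose that $Q_+$ is overtwisted.

By interior surgery we make $C_0\to B$ $m$--connected \cite[Chapter 1]{Wa1}. Then $(C_0,Q_+)$ is $(m-1)$--connected. If $m\geq3$, it follows from \cite[Theorem 3]{Wa2} that $C_0$ is built on $Q_+$ without handles of index less than $m$.

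If $m=2$ we use further surgery. Close up the core of each $1$--handle by an arc in $Q_+$, so that the resulting loop is null-homotopic in $B$. This is possible because $\pi_1(Q_+)\to\pi_1(B)$ is onto. Surgery over $B$ on the loop replaces the $1$--handle by a $2$--handle.

In both cases $C_0$ is now built on $Q_-$ from handles of index at most $m$. Remove an open ball, and regard its boundary as part of the negative end. This adds one $1$--handle. Relative to $\bd C_0$, the result has homotopy dimension at most $2m-1$. The map $SO(2m)/U(m)\to SO/U$ is $(2m-1)$--connected. Hence the stable complex structure comes from an almost complex structure extending the given one near $\bd C_0$.

Give the sphere an overtwisted contact structure in the induced class. Attach the $1$--handles, and then apply (a) to the other handles, keeping them away from an overtwisted disc. The resulting structure on $Q_+$ is overtwisted and homotopic to the given one. By (b) we can make the two equal, without changing the homotopy class of the almost complex structure relative to $\bd C_0$.
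\end{proof}

\section{Exchanging two divisors}\label{exchange}

Let $X_0,X_1$ be closed symplectic $B$--manifolds of dimension $2n\geq2$, polarized by $\cL$. Let $\cX$ be a $B$--bordism between them.

\begin{definition}\label{share}
We say that $X_0$ and $X_1$ {\em share a divisor of degree $r$ along $\cX$} if $\cL^r$ has a transverse section $s$ over $\cX$, with zero set $F\times[0,1]$, such that:
\begin{enumerate}
\item $s|_{X_i}$ is a section of Donaldson's construction, with zero set $F\times\{i\}$;
\item the two symplectic forms on $F$ are equal;
\item the stable complex structure on $F\times[0,1]$ is the product one.
\end{enumerate}
\end{definition}

\begin{proposition}\label{swap}
Suppose that $X_0$ and $X_1$ share a divisor of degree $r$ along $\cX$, and that the maps $X_i\to B$ are $n$--connected. Then there is a chain over $(B,\xi+\cL)$ from $W(X_0)^{(2r)}$ to $W(X_1)^{(2r)}$.

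Over its trace there is a section that equals $z^{2r}$ at both ends and is a positive multiple of the unit section on the side. The zero cycle of this section is homologous in $B$ to $2r\,\cX$, relative to the ends.
\end{proposition}

\begin{proof}
{\em Step 1: normalization.} A homotopy of the $B$--structure of $X_1$ changes $\cX$ and the zero cycle of a chain in the same way. So we may suppose that the $B$--structure and $s$ are independent of the second factor on a tubular neighbourhood $N\times[0,1]$ of $F\times[0,1]$. By Lemma~\ref{normal} we may also suppose that $s$ is holomorphic on each $X_i$, and that $\omega,\nabla,J,s$ agree on the two copies of $N$. Then $W(X_0)$ and $W(X_1)$ agree over $N$.

On either $W(X_i)$, the function $g=s/z^r$ is holomorphic away from the zero section. For $b\in\CC^*$ consider the holomorphic section
$$\sigma_b=z^r-s/b=z^r(1-g/b).$$
It vanishes transversally along a closed submanifold $Y_b$, which is the $r$--fold cover of $X_i$ branched along $F$. If $b\neq c$, then $Y_b\cap Y_c=F$. For $0<\tau<1$ put
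\begin{equation}\label{weights}
\lambda_\tau=(1-\tau)\lambda_{\sigma_b}+\tau\lambda_{\sigma_c},\qquad
\Phi_\tau=-\frac{1-\tau}r\log\|\sigma_b\|-\frac\tau r\log\|\sigma_c\|.
\end{equation}
By (\ref{potential}), $\lambda_\tau=d^c\Phi_\tau$ is a primitive of the symplectic form off $Y_b\cup Y_c$.

The function $\Phi_\tau$ has no critical points near $Y_b\cup Y_c$. Near a point outside $F$, one of the forms $\nabla\sigma_b/\sigma_b$, $\nabla\sigma_c/\sigma_c$ blows up and the other is bounded. Near $F$ the map $(\nabla z,\nabla s)$ is onto. So there is a vector $w$ with $\nabla_wz=z$ and $\nabla_ws=rs$, and then $d\Phi_\tau(w)=-1$. Hence, for a large constant $\kappa$, the set
$$U_\tau=\{\Phi_\tau\geq\kappa\}$$
is a small neighbourhood of $Y_b\cup Y_c$ whose boundary is concave for $\lambda_\tau$. One constant serves for any compact set of parameters $(b,c,\tau)$.

\smallskip
{\em Step 2: the mixed caps.} The set $U_{1/2}$ is a cap, polarized by $\cL^{2r}$, whose unit section is the phase of $\sigma_b\sigma_c$. Over the complement of a small neighbourhood of $F$, it consists of two disjoint pieces, one near $Y_b$ and one near $Y_c$. Take the first piece from $W(X_0)$ and the second from $W(X_1)$, and glue them to the common part over $N$. This gives a cap $U(b,c)$ over $B$.

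The space of pairs $b\neq c$ in $\CC^*$ is connected, so all these caps are deformations of one another. We shall join $W(X_0)^{(2r)}$ to $U(b,c)$ for some large $b>0$ and small $c>0$. With the indices interchanged, the same argument joins $W(X_1)^{(2r)}$ to some $U(c',b')$. This will give the required chain.

\smallskip
{\em Step 3: an extension of $W(X_0)$.} Let $P_i$ be the unit circle bundle of $\cL$ over $X_i$, and let $Q_i$ be its part over the complement of the interior of $N$. The unit circle bundle over the corresponding part of $\cX$ is a bordism $C_0$ from $Q_1$ to $Q_0$. It maps to $B_1\times S^1$, with second component $\arg g$. Its stable tangent bundle is pulled back from $\xi$.

The map $Q_0\to B_1\times S^1$ is $n$--connected. Indeed, $\arg g$ is an open book fibration of $P_0$. Its page covers the Weinstein domain $X_0\setminus{\rm int}\,N$, so it has handles of index at most $n$. Hence the inclusion of the page in $P_0$ is $n$--connected. The map $P_0\to B_1$ is also $n$--connected, because $X_0\to B$ is. Thus our map is $n$--connected on the fibres over $S^1$.

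Apply Proposition~\ref{cobordism} over $B_1\times S^1$, with $m=n+1$. Glue the result, which we call the {\em core}, to the symplectization of $P_0|_N=P_1|_N$. After rescaling and adding collars we get a Weinstein cobordism $C$ from $P_1\sqcup S^{2n+1}$ to $P_0$. In the notation of (\ref{model}), its Liouville form is $\frac12\alpha$ on $P_0$ and $\rho_1\alpha$ on $P_1$, for some small $\rho_1$. Over $N$ it is $\rho\alpha$, with $\rho_1\leq\rho\leq\frac12$. For $\rho_2<\rho_1$ put
$$W=W(X_0)_{\rho\geq1/2}\ \cup\ C\ \cup\ W(X_1)_{\rho_2\leq\rho\leq\rho_1}.$$
The map to $B_1$ trivializes $\cL$ over $C$, and the Liouville form defines its connection there. So $W$ is a cap over $B$ and an extension of $W(X_0)$.

By Lemma~\ref{convex}(ii), we can extend $J$ over the core, and extend $z$ as a nowhere zero holomorphic section. We may take $\|z\|$ locally constant on $\bd W$. The map to $S^1$ lets us extend $g$ as a nowhere zero {\em smooth} function on the core. We choose it so that $0$ is a regular value of $\arg g$, and so that $g$ is a negative constant near $S^{2n+1}$.

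Choose $c>0$ so small that the set $\{|g|\leq c\}$ meets $W(X_0)_{\rho\geq1/2}\cup C$ and $W(X_1)_{\rho\geq\rho_1}$ only over the interior of $N$. Then choose $\rho_2$ so small that $|g|<c/2$ near $\rho=\rho_2$, and cut $g$ off to zero there. Finally, choose $b>0$ larger than the maximum of $|g|$ outside $W(X_0)_{\rho>1/2}$.

The sections $\sigma_b$ and $\sigma_c$ are now defined on all of $W$, and they are positive multiples of $z^r$ near $\bd W$. The zero set of $\sigma_b$ is $Y_b\subset W(X_0)$. The zero set of $\sigma_c$, together with a neighbourhood, is a copy of $Y_c\subset W(X_1)$. Hence $U(b,c)\subset W$.

\smallskip
{\em Step 4: $W^{(2r)}$ is an extension of $U(b,c)$.} Define $\lambda_\tau$ and $\Phi_\tau$ on $W\setminus(Y_b\cup Y_c)$ by (\ref{weights}). Each $\lambda_\tau$ is a primitive of the symplectic form, equal to $\lambda_z$ near $\bd W$. So for any $\tau_0\in(0,\frac12)$ and large $\kappa$,
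$$(W\setminus{\rm int}\,U_\tau,\ \lambda_\tau),\qquad\tau_0\leq\tau\leq\tfrac12,$$
is a family of Liouville cobordisms. It suffices to show that its first member is of Weinstein type.

The difference $\lambda_\tau-d^c\Phi_\tau$ is supported in the core and the cut-off region, since $g$ is holomorphic elsewhere. This compact set is independent of $b$ and $\tau$, and it misses $Y_c$. As $z$ is holomorphic, the difference depends only on the derivatives of the local branches of
$$(1-\tau)\log(1-g/b)+\tau\log(1-g/c).$$
With $c$ fixed, its $C^1$--norm is therefore $O(b^{-1}+\tau)$.

Take $b$ large and $\tau_0$ small. Then $\lambda_{\tau_0}$ is joined linearly to $d^c\Phi_{\tau_0}$ through Liouville forms, and $dd^c\Phi_{\tau_0}$ tames $J$. Lemma~\ref{convex}(i) applies. This completes the construction of the chain.

\smallskip
{\em Step 5: the zero cycle.} On the caps $U(b,c)$ we use the section $\sigma_b\sigma_c$. On $W$ we join it to $z^{2r}$ through the sections
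$$z^{2r}(1-tg/b)(1-tg/c),\qquad0\leq t\leq1,$$
which are positive multiples of $z^{2r}$ on $\bd W$. We do the same in the other half of the chain.

Let $K=X_0\cup_NX_1$, with its map to $B$. It has dimension $2n$, so $H_{2n+1}(B)$ injects into $H_{2n+1}(B,K)$, and we may compute in the latter group. Outside the two cores, the map from the trace to $B$ factors through $K$.

Over the core of $W$ the zero set is $\{g=c/t\}$. It is transverse, and it projects diffeomorphically onto $\{\arg g=0\}$. The core comes from $C_0$ by a bordism over $B_1\times S^1$, followed by removal of a ball away from this level set. So the level set is bordant to the corresponding one in $C_0$, which is an $r$--fold cover of $\cX\setminus({\rm int}\,N\times[0,1])$. Thus each core contributes $\pm r[\cX]$. The total has boundary $2r([X_1]-[X_0])\neq0$ in $H_{2n}(K)$, so both signs are positive.
\end{proof}

\section{The classification}\label{classification}

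The induction has to keep track of a bordism, so we prove two statements together.

\begin{proposition}\label{induction}
Let $M_0,M_1$ be closed connected symplectic $B$--manifolds of dimension $2n\geq2$, polarized by $\cL$, with $(n-1)$--connected maps to $B$.
\begin{enumerate}
\item[{\rm(i)}] Let $n\geq2$. Let $\cM$ be a $B$--manifold bounded by $M_1$, $-M_0$, and a closed manifold on which a power of $\cL$ has a given unit section. Then equal powers of $M_0$ and $M_1$ are joined by a chain over $B$ whose trace $\cW$ satisfies $[\cW\cup-\cM]=0$ in $\Omega^\infty_{2n+1}$.
\item[{\rm(ii)}] Every $B$--bordism between $M_0$ and $M_1$ is bordant, relative to its boundary, to one along which they share a divisor.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with (ii) for $n=1$. Make the bordism connected by surgery. Extend Donaldson sections of $\cL^r$ on the two surfaces to a transverse section. Its zeros on each surface are positive. So its zero set consists of circles and of arcs from $M_0$ to $M_1$. Join the circles to one arc by band sums. The resulting union of arcs has the same relative homology class, so it is the zero set of another extension. The third condition of Definition~\ref{share} holds because $SO/U$ is simply connected.

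Next we deduce (i) in dimension $2n$ from (ii) in dimension $2n-2$. Take Donaldson submanifolds $X_i\subset M_i$ of a sufficiently divisible degree $k_0$. Extend their sections to a transverse section over $\cM$, equal to a power of the given one on the remaining boundary. Its zero set $\cX$ is a bordism between $X_0$ and $X_1$ over $(B,\xi-\cL^{k_0})$. We polarize the $X_i$ by $\cL^{k_0}$. The maps $X_i\to B$ are $(n-1)$--connected.

By (ii), $\cX$ is bordant to some $\cX'$ along which $X_0$ and $X_1$ share a divisor, say of degree $r$. Proposition~\ref{swap} joins $W(X_0)^{(2r)}$ to $W(X_1)^{(2r)}$. Lemma~\ref{normal} joins these caps to $M_0^{(2rk_0)}$ and $M_1^{(2rk_0)}$. On the trace of the resulting chain, the zero cycle is homologous to $2r\cX'$. On $\cM$, the zero cycle of the $2r$--th power of our section is $2r\cX$. These are homologous, so (i) follows from Lemma~\ref{rational}.

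Finally we deduce (ii) from (i) in the same dimension. Apply (i) to the given bordism $\cM$. For sufficiently divisible $k$, the class of $\cW\cup-\cM$ vanishes in $\Omega_{2n+1}(B,B_k)$. So $\bd'\cW$ bounds a $B$--manifold $T$ over which the unit section of $\cL^k$ extends, and $\cM'=\cW\cup T$ is bordant to $\cM$ relative to the boundary.

For $k$ large, Theorem~\ref{invariance} gives a section over $\cW$, and this extends without zeros over $T$. Its zero set is the union of the symplectic manifolds $Z_t$. Moser's theorem identifies that union with $Z_0\times[0,1]$, with constant symplectic form. The stable complex structure of $\cW$ is induced by the symplectic forms of the $W_t$. So that of the zero set is induced by the forms of the $Z_t$, and is the product one. Hence $M_0$ and $M_1$ share a divisor along $\cM'$.
\end{proof}

\begin{theorem}\label{main}
Let $M_0,M_1$ be closed connected symplectic manifolds of dimension $2n\geq4$ with rational symplectic classes. They have the same hyperplane type if and only if, for sufficiently divisible $k$, there is a symplectomorphism $Z_k(M_0)\cong Z_k(M_1)$ under which the normal bundles are isomorphic.
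\end{theorem}

\begin{proof}
Suppose that they have the same hyperplane type. After multiplying both forms by the same integer, we have $a=c_1(\cL)$ for a line bundle $\cL$ on $B$. Its pull-backs polarize the $M_i$. Any other polarizing bundle differs by torsion, so it gives the same Donaldson submanifolds for sufficiently divisible $k$.

By Lemma~\ref{rational}, the equality $a\cap f_{0*}[M_0]=a\cap f_{1*}[M_1]$ says that $[M_0]=[M_1]$ in $\Omega_{2n}^\infty$. So there is a manifold $\cM$ as in Proposition~\ref{induction}(i), and we obtain a chain between equal powers of $M_0$ and $M_1$. Theorem~\ref{invariance} gives the symplectomorphisms. The normal bundles are the restrictions of $\cL^k$ to the two ends of $Z_0\times[0,1]$, so they are isomorphic.

Conversely, suppose that $Z=Z_k(M_0)\cong Z_k(M_1)$, with isomorphic normal bundles. Take $B=M_0\cup_ZM_1$. Since $Z\to M_i$ is $(n-1)$--connected, so is $M_i\to B$. The tangent bundles glue to a bundle $\xi$. The line bundles dual to $Z$ glue to a bundle whose rational Chern class we call $ka$. Both $a\cap[M_0]$ and $a\cap[M_1]$ are equal to $[Z]/k$.
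\end{proof}

\begin{corollary}\label{cor}
Let $M_0,M_1$ be as in Theorem~\ref{main}, and let $k$ be sufficiently divisible.
\begin{enumerate}
\item[{\rm(i)}] If there is a homotopy equivalence $M_0\to M_1$ preserving the symplectic classes and the stable complex tangent bundles, then $Z_k(M_0)$ and $Z_k(M_1)$ are symplectomorphic.
\item[{\rm(ii)}] If $M_0$ and $M_1$ have the same hyperplane type, then $M_1$ is obtained from $M_0$ by removing one Weinstein domain and gluing in another.
\item[{\rm(iii)}] If $M_0$ has the hyperplane type of a projective manifold with a rational K\"ahler form, then $Z_k(M_0)$ is symplectomorphic to a projective manifold. In particular, it is formal and hard Lefschetz.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i) take $B=M_1$. In (ii), the two Donaldson submanifolds have symplectomorphic neighbourhoods, and the complements are Weinstein by \cite{Gi}. For (iii), Donaldson's sections on a projective manifold can be taken holomorphic \cite{Do1}.
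\end{proof}

\section{Examples}\label{examples}

We compute the hyperplane type in three situations.

\medskip
\noindent{\bf Example 1} {\it Simply connected $6$--manifolds.} Let $M$ be a closed simply connected symplectic $6$--manifold with integral class $a=[\omega]$. Let $\Gamma(M)\subset\ZZ^2$ be the image of $(a,c_1)\colon H_2(M;\ZZ)\to\ZZ^2$.

\begin{proposition}\label{six}
Two such manifolds have symplectomorphic Donaldson submanifolds of all sufficiently divisible degrees if and only if they have the same subgroup $\Gamma$ and the same numbers
$$a^3,\qquad a^2c_1,\qquad a\,c_1^2,\qquad a\,c_2.$$
\end{proposition}

\begin{proof}
Let $B$ be the homotopy fibre of the map $\CP^\infty\times BU\to K(\ZZ^2/\Gamma,2)$. The map $(a,TM)$ lifts to a $2$--connected map $M\to B$. The rational cohomology of $B$ is generated by $a$ and the Chern classes. So the four numbers determine $a\cap[M]$, and Theorem~\ref{main} applies.

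Conversely, $H_2(Z_k(M))\to H_2(M)$ is onto. By adjunction, $\Gamma$ and the four numbers can therefore be computed from $k$ and the symplectic manifold $Z_k(M)$.
\end{proof}

In particular, the remaining homology of $M$ and the remaining part of its cubic form have no effect on $Z_k(M)$.

\medskip
\noindent{\bf Example 2} {\it Knot surgery.} Let $S_K$ be obtained from an elliptic K3 surface by Fintushel--Stern surgery along a fibre $T$, using a fibred knot $K$ of genus $h$ \cite{FS}. The homology of $S_K$ is identified with that of the K3 surface, and $c_1(S_K)$ is dual to $-2h[T]$. The symplectic class can be chosen integral and independent of $K$.

Different Alexander polynomials give different Seiberg--Witten invariants of $S_K$. Gromov invariants also distinguish the corresponding symplectic structures on $S_K\times S^2$ \cite{IP}. However, for a fixed integral area of $S^2$, the invariants in Proposition~\ref{six} depend only on $h$. So for any two fibred knots of the same genus, $Z_k(S_K\times S^2)$ and $Z_k(S_{K'}\times S^2)$ are symplectomorphic when $k$ is sufficiently divisible.

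\medskip
\noindent{\bf Example 3} {\it Complete intersections.} Let $X_n(\mathbf d)$ be a smooth complete intersection of complex dimension $n$ and multidegree $\mathbf d=(d_1,\dots,d_l)$, with the Fubini--Study form.

\begin{proposition}\label{ci}
Let $n\geq2$, and suppose that
$$\prod d_i=\prod d'_i,\qquad\sum(d_i^{\,j}-1)=\sum\bigl((d'_i)^j-1\bigr)\quad(1\leq j\leq n).$$
Then $X_n(\mathbf d,k)$ and $X_n(\mathbf d',k)$ are symplectomorphic for sufficiently divisible $k$.
\end{proposition}

\begin{proof}
These are the Donaldson submanifolds of $M_0=X_{n+1}(\mathbf d)$ and $M_1=X_{n+1}(\mathbf d')$. The maps $M_i\to\CP^\infty$ are $(n+1)$--connected. The stable tangent bundles are pulled back from bundles $\xi_i$ on $\CP^\infty$.

The hypothesis on the power sums says that ${\rm ch}(\xi_1-\xi_0)$ vanishes through degree $2n$. As $K(\CP^n)$ is torsion-free, $\xi_1-\xi_0$ is trivial on $\CP^n$. So it lifts to the $n$--connected cover $G$ of $BU$. Let $B=\CP^\infty\times G$, and let $\xi$ be the sum of $\xi_0$ and the universal bundle on $G$. Map $M_0$ to $G$ by a constant map, and map $M_1$ to $G$ by this lift. Both maps to $B$ are $n$--connected, and both pull $\xi$ back to the tangent bundle.

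The rational cohomology of $G$ is generated by components of the Chern character. Through degree $2n$ these vanish on both manifolds. Hence $a\cap[M_i]$ depends only on the total degree, and Theorem~\ref{main} applies.
\end{proof}

Distinct multidegrees with equal invariants were found by Libgober and Wood \cite{LW}. Here is a short construction. The $n+2$ pairs $(2^i,2^{2n+4-i})$, $1\leq i\leq n+2$, all have the same product. Associate to a pair $(p,q)$ the vector
$$(1,\ p+q,\ \dots,\ p^n+q^n)\in\ZZ^{n+1}.$$
These vectors satisfy a non-trivial integral relation. Its positive and negative parts give two multidegrees that have no common entry and satisfy the hypothesis of Proposition~\ref{ci}.

Thus in every complex dimension $n\geq2$ there are symplectomorphic complete intersections with different multidegrees. For $n=2$ they are, in particular, diffeomorphic $4$--manifolds.

\end{document}
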